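\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\dd}{{\rm d}}
\newcommand{\TV}{{\rm TV}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Uniqueness for Isothermal Gas Dynamics]
{Strong Traces and Uniqueness of Bounded Entropy Solutions of the Euler Equations for Isothermal Gas Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

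\begin{abstract}
We study the uniqueness of the entropy solutions in $L^\infty$ that compensated compactness provides for the isothermal Euler equations.
We prove that, for initial data of arbitrarily large total variation and with density bounded below, there is only one such solution.
No regularity, trace property, or absence of vacuum is assumed of the solution.
The main step is to show that every bounded entropy solution has strong traces on both sides of every Lipschitz curve.
This follows from a rigidity theorem in a half-plane, proved by analytic continuation in the parameter of the weak entropies.
The traces are combined with an explicit weighted relative entropy inequality, valid for shocks of any strength, to bound the total variation.
As applications, the isothermal limit $\gamma\to1$, the vanishing viscosity approximation, and the Godunov and Lax--Friedrichs schemes with a vacuum cut-off all converge to Nishida's solution, without passing to subsequences.
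\end{abstract}

\maketitle

\section{Introduction}

We study the uniqueness of entropy solutions in $L^\infty$ of the one-dimensional Euler equations for an isothermal gas:
\begin{equation}\label{E}
\partial_t\rho+\partial_x m=0,\qquad
\partial_t m+\partial_x\Big(\frac{m^2}{\rho}+\rho\Big)=0 .
\end{equation}
Here $\rho\ge0$ is the density, $m$ is the momentum, and $u=m/\rho$ is the velocity wherever $\rho>0$.
We abbreviate \eqref{E} as $\partial_tU+\partial_xF(U)=0$ with $U=(\rho,m)$, and prescribe
\begin{equation}\label{ID}
U|_{t=0}=U_0 .
\end{equation}

There are two existence theories for large data.
Nishida \cite{Nishida} used the Glimm scheme to construct $BV$ solutions away from the vacuum, and Colombo--Risebro \cite{CR} obtained a Lipschitz semigroup of such solutions.
Huang--Wang \cite{HW} constructed solutions in $L^\infty$, which may contain the vacuum, by compensated compactness; see also LeFloch--Shelukhin \cite{LS}.
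Chen--Huang--Wang \cite{CHW} proved that isentropic flows converge to solutions of the second kind, along a subsequence, as the adiabatic exponent $\gamma$ tends to $1$.
Compensated compactness gives no bound on the variation and no lower bound on the density.
Thus it does not tell whether the two theories produce the same solution from the same data.
This question goes back to the first applications of the method to systems by DiPerna \cite{DiPerna83}.

Uniqueness is well understood if the competing solutions are known to be in $BV$.
We refer to DiPerna \cite{DiPerna79} and Chen--Frid--Li \cite{CFL} for Riemann solutions, and to Bressan--LeFloch \cite{BL}, Bressan \cite{Bressan}, and Bressan--De Lellis \cite{BDL} for the general theory.
For competitors in $L^\infty$, the relative entropy method was extended to shocks by Leger--Vasseur \cite{LV} and Kang--Vasseur \cite{KV}, by means of shifts and weights.
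With the sharp estimates of \cite{GKV}, Chen--Krupa--Vasseur \cite{CKV} then proved the uniqueness of small $BV$ solutions of $2\times2$ systems among bounded solutions, and Cheng \cite{Cheng} treated large $BV$ solutions for the isothermal gas.
All of these $L^\infty$ results \emph{assume} that the competitor has strong traces along Lipschitz curves.
Such traces exist for scalar laws by Vasseur \cite{Vasseur} and De Lellis--Otto--Westdickenberg \cite{DOW}.
For gas dynamics, trace and regularity results were obtained by Golding \cite{Golding} and Ancona--Marconi--Talamini \cite{AMT} when $\gamma=3$, where the kinetic equation resembles the scalar one.
To our knowledge, neither the traces nor the unconditional uniqueness was known for \eqref{E}, even for small data.

In this paper we prove both.
Every bounded entropy solution of \eqref{E} has strong traces.
If $U_0\in BV$ and $\inf\rho_0>0$, then the bounded entropy solution is unique, whatever the size of the data.

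We start from the idea on which \cite{CHW} rests.
The weak entropies $\eta_\xi$ of \cite{HW} are analytic in $\xi$, so it is enough to control their dissipation for $\xi$ in an arbitrarily small interval.
In \cite{CHW} this gives compactness. Here it gives regularity.
We blow up the solution at a point of a curve, as in \cite{Vasseur}.
The dissipation vanishes in the limit, and we obtain conservation laws for complex $\xi$.
After a suitable normalization, the inner products of the entropies are given by the Szeg\H{o} kernel of the upper half-plane.
As in the classical Pick--Loewner theory \cite{Donoghue}, the normalized entropies then extend to the whole upper half-plane, with polynomial growth.
Since $\eta_\xi$ has essential singularities at $\xi=\pm1$, the blow-up must be constant.

To pass from traces to uniqueness, we compare the solution with weighted and shifted fronts.
This strategy is that of \cite{CKV,Cheng}.
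We need a version that admits the vacuum and uses traces only in an averaged sense, and we prove it in full.
Its main ingredient is an explicit inequality which holds for every shock and for every weight ratio smaller than the density ratio.

The paper has the following structure.
Section 2 contains the definitions, the known results that we use, and the main theorems.
The rigidity theorem is proved in \S3, and the strong traces are obtained in \S4.
Single fronts are analyzed in \S5, and the total variation is estimated in \S6.
Uniqueness is proved in \S7.
In \S8, we identify the limits of the approximations.

\section{Entropy Solutions of the Isothermal Euler Equations}

For $w_0>0$, define the compact convex set
\[
\K=\{(\rho,m)\,:\,\rho>0,\ \ln\rho+|u|\le w_0\}\cup\{(0,0)\}.
\]
The bounds $0\le\rho\le C$ and $|m|\le\rho(|\ln\rho|+C)$ of \cite{CHW,HW} hold for some $C$ if and only if $U$ takes values in $\K$ for some $w_0$.

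\subsection{Entropy pairs}
The mechanical energy and its flux are
\[
\eta_*=\tfrac12\rho u^2+\rho\ln\rho,\qquad q_*=u(\eta_*+\rho).
\]
In terms of the Riemann invariants $W=\frac12(\ln\rho+u)$ and $Z=\frac12(\ln\rho-u)$, the weak entropy pairs of \cite{HW} are
\begin{equation}\label{etaxi}
\eta_\xi=\exp\Big(\frac{W}{1-\xi}+\frac{Z}{1+\xi}\Big),\qquad q_\xi=(u+\xi)\eta_\xi .
\end{equation}
The function $\eta_\xi$ is convex in $U$ for $\xi\in(-1,1)$.
For complex $|\xi|\le\frac12$, we have $\re\frac1{1\mp\xi}\in[\frac23,2]$.
Since $W,Z\le w_0/2$ on $\K$, it follows that $|\eta_\xi|\le C\rho^{2/3}$ there.
Thus $F$, $\eta_*$, $q_*$, $\eta_\xi$, and $q_\xi$ are continuous on $\K$ and vanish at the vacuum, and $\xi\mapsto(\eta_\xi,q_\xi)\in C(\K)^2$ is bounded and holomorphic for $|\xi|<\frac12$. Moreover,
\begin{equation}\label{taylor}
(\eta_0,q_0)=(\rho,m),\qquad \partial_\xi(\eta_\xi,q_\xi)|_{\xi=0}=(m,\rho u^2+\rho).
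\end{equation}

\begin{definition}\label{def}
A measurable function $U$ on $\R^2_+=(0,\infty)\times\R$ is a bounded entropy solution of \eqref{E}--\eqref{ID} if it takes values in $\K$ for some $w_0$, and the following hold.
\begin{enumerate}
\item[(i)] For all $\phi\in C_c^\infty([0,\infty)\times\R)$,
\[
\iint\big(U\phi_t+F(U)\phi_x\big)\,\dd x\dd t+\int U_0\,\phi(0,x)\,\dd x=0 .
\]
\item[(ii)] For all such $\phi\ge0$,
\[
\iint\big(\eta_*(U)\phi_t+q_*(U)\phi_x\big)\,\dd x\dd t+\int\eta_*(U_0)\,\phi(0,x)\,\dd x\ge0 .
\]
\item[(iii)] For some $\delta_0\in(0,\frac12)$ and all $\xi\in(-\delta_0,\delta_0)$,
\[
\partial_t\eta_\xi(U)+\partial_xq_\xi(U)\le0\qquad\mbox{in $\mathcal D'(\R^2_+)$}.
\]
\end{enumerate}
\end{definition}

The constants $w_0$ and $\delta_0$ may depend on the solution.
The isothermal limits of \cite[Theorem 2.3]{CHW} belong to this class, with $\delta_0=\sqrt2-1$.
We always take the representative for which $t\mapsto U(t)$ is weak-$*$ continuous.
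The next result is used only in \S8.

\begin{theorem}[Compactness; \cite{HW} and {\cite[Theorem 2.2]{CHW}}]\label{thm:HW}
Let $U^\varepsilon$ take values in a fixed set $\K$.
Assume that $\partial_t\eta_\xi(U^\varepsilon)+\partial_xq_\xi(U^\varepsilon)$ is compact in $H^{-1}_{\rm loc}(\R^2_+)$ for each $\xi$ in some interval $(-\delta_0,\delta_0)$.
Then a subsequence converges in $L^p_{\rm loc}$ for all $p<\infty$.
\end{theorem}

\subsection{Waves and $BV$ solutions}
Write $[f]=f(U_+)-f(U_-)$.
We call $(U_-,U_+,\sigma)$ \emph{admissible} if
\begin{equation}\label{RH}
[F]=\sigma[U],\qquad d:=\sigma[\eta_*]-[q_*]\ge0 .
\end{equation}
This includes the case $U_-=U_+$ with any $\sigma$.
If $U_-\ne U_+$, a direct computation shows that neither state is the vacuum and that the mass flux $j=\rho_\pm(u_\pm-\sigma)$ satisfies
\begin{equation}\label{dformula}
j^2=\rho_-\rho_+,\qquad j[u]=-[\rho],\qquad d=j(\sinh\tau-\tau)\quad\mbox{with }\tau=\ln\frac{\rho_+}{\rho_-}.
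\end{equation}
The jump is a $1$-shock if $j>0$, and a $2$-shock if $j<0$.

Set $\varphi(s)=2\sinh(s/2)$ for $s>0$, and $\varphi(s)=s$ for $s\le0$.
Across a wave of strength $s$, from left to right, $(\ln\rho,u)$ changes by
\begin{equation}\label{waves}
(s,-\varphi(s))\ \mbox{ for a $1$-wave},\qquad(-s,-\varphi(s))\ \mbox{ for a $2$-wave}.
\end{equation}
The wave is a shock if $s>0$, and a rarefaction if $s<0$.
These increments do not depend on the left state, which is the observation of \cite{Nishida}.

Let $\TV(U;I)$ be the sum of the variations of $\ln\rho$ and $u$ on an open interval $I$, and set
\[
\|U\|_{\rm BV}=\sup(|\ln\rho|+|u|)+\TV(U;\R).
\]
This is finite if and only if $U$ has bounded variation and $\inf\rho>0$.

\begin{theorem}[Semigroup; \cite{CR}]\label{thm:CR}
For each $M>0$, there are a set $\mathcal D$ on which $\|\cdot\|_{\rm BV}$ is bounded, a semigroup $S_t:\mathcal D\to\mathcal D$, and constants $L_S,\Lambda_S$ with the following properties.
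The set $\mathcal D$ contains every $U$ with $\|U\|_{\rm BV}\le M$ that equals $(1,0)$ outside a bounded interval.
The trajectories satisfy {\rm (i)--(ii)} of Definition {\rm\ref{def}}, and
\begin{equation}\label{Lip}
\|S_tU-S_tU'\|_{L^1(\alpha+\Lambda_St,\,\beta-\Lambda_St)}\le L_S\|U-U'\|_{L^1(\alpha,\beta)} .
\end{equation}
\end{theorem}

We have written the Lipschitz estimate in its usual local form, which includes the finite speed of propagation of the front tracking limits.
The trajectories also satisfy (iii).
Indeed, the entropy production of a $BV$ solution is concentrated on its shocks.
The shock speed is monotone along the shock curves, so each shock dissipates every convex entropy; see \cite[Chapter 8]{Dafermos}.
The same applies to Nishida's solution.

\subsection{Main theorems}
The first theorem holds for arbitrary data in $\K$.

\begin{theorem}[Strong Traces]\label{thm:trace}
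Let $U$ be a bounded entropy solution, and let $h:[0,\infty)\to\R$ be Lipschitz.
Then there are measurable functions $U_\pm:(0,\infty)\to\K$ such that, for a.e. $t$,
\begin{equation}\label{trace}
\lim_{r\to0}\frac1{r^2}\int_{t-r}^{t+r}\!\!\int_0^r|U(s,h(s)\pm y)-U_\pm(t)|\,\dd y\dd s=0,
\end{equation}
and $(U_-(t),U_+(t),\dot h(t))$ is admissible. Moreover, for every $T>0$,
\begin{equation}\label{trace2}
\lim_{r\to0}\frac1r\int_0^T\!\!\int_0^r|U(t,h(t)\pm y)-U_\pm(t)|\,\dd y\dd t=0 .
\end{equation}
\end{theorem}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\|U_0\|_{\rm BV}<\infty$.
Then \eqref{E}--\eqref{ID} has exactly one bounded entropy solution $U$, which is therefore Nishida's solution.
It is bounded away from the vacuum, and $\TV(U(t);\R)\le10\,\TV(U_0;\R)$ for all $t\ge0$.
\end{theorem}

\begin{remark}
The traces in \eqref{trace} are one-sided approximate limits.
The hypothesis made in \cite{LV,CKV} involves an essential supremum in $y$.
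We do not prove that form, and Lemma {\rm\ref{lem:shift}} removes the need for it.
We make no claim of uniqueness for initial data that contain the vacuum or have infinite variation.
\end{remark}

\section{Rigidity in a Half-Plane}

In this section, we classify the possible blow-up limits.
Let $\HH=\{(t,x):t\in\R,\ x>0\}$ and $\Xi=\mathbb Q\cap(-\delta_0,\delta_0)$.
For a Young measure $\nu_{t,x}$ on $\K$, we write $\av f=\int f\,\dd\nu_{t,x}$.

\begin{proposition}\label{prop:rigid}
Assume that there are constants $Q(\xi)$ such that, for all $\xi,\xi'\in\Xi$,
\begin{align}
&\iint_\HH\big(\av{\eta_\xi}\phi_t+\av{q_\xi}\phi_x\big)\,\dd x\dd t+Q(\xi)\int\phi(t,0)\,\dd t=0\quad\mbox{for all }\phi\in C_c^1(\R^2),\label{H1}\\
&(\xi-\xi')\av{\eta_\xi\eta_{\xi'}}=\av{q_\xi}\av{\eta_{\xi'}}-\av{\eta_\xi}\av{q_{\xi'}}\quad\mbox{a.e. in }\HH .\label{H2}
\end{align}
Then $\nu_{t,x}=\delta_{U_*}$ a.e., where $U_*$ is the only state in $\K$ with $q_\xi(U_*)=Q(\xi)$ for all $\xi\in\Xi$.
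\end{proposition}

\begin{proof}
Use \eqref{H1} with one test function to extend $Q$ holomorphically to $|\xi|<\frac12$.
By analyticity, \eqref{H1}--\eqref{H2} then hold for all complex $|\xi|,|\xi'|<\frac12$.
The proof has five steps.

\smallskip
1. \emph{Potentials.}
By \eqref{H1}, the field $(\av{\eta_\xi},\av{q_\xi})$, extended by $(0,Q(\xi))$ for $x<0$, is divergence free in $\R^2$.
Hence there is a Lipschitz function $\Psi_\xi$ on $\overline\HH$ with
\begin{equation}\label{Psi}
\partial_x\Psi_\xi=\av{\eta_\xi},\qquad\partial_t\Psi_\xi=-\av{q_\xi},\qquad\Psi_\xi(t,0)=-Q(\xi)t .
\end{equation}
The functions $\xi\mapsto(\Psi_\xi+Q(\xi)t)/x$ are holomorphic, real for real $\xi$, and bounded uniformly in $(t,x)$.

Set $\Psi'=\partial_\xi\Psi_\xi|_{\xi=0}$, $J=Q(0)$, and $P=Q'(0)$.
By \eqref{taylor}, there is a function $\Theta$ with $\Theta(0,0)=0$ and Lipschitz gradient $(\Theta_t,\Theta_x)=(-\Psi',\Psi_0)$. It satisfies
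\[
\Theta_{tt}=\av{\rho u^2+\rho},\qquad\Theta_{tx}=-\av{\rho u},\qquad\Theta_{xx}=\av\rho,
\]
together with $\Theta(t,0)=\frac12Pt^2$ and $\Theta_x(t,0)=-Jt$.
Thus $\Theta$ is convex, and $P\ge0$.
If $P=0$, then $t\mapsto\Theta(t,x)+Jtx$ is convex and bounded by $Cx^2$, hence constant.
In this case $\Theta_{tt}=0$, so that $\nu_{t,x}=\delta_{(0,0)}$.
In Steps 2--4, we assume $P>0$.

\smallskip
2. \emph{Claim}: There are $\epsilon,c,C>0$ and a disc $D\subset\{\im\xi>0\}$ centered at $i\epsilon$ such that, for $\xi\in D$, we have $|Q(\xi)|\ge c$, and $T_\xi:=-\Psi_\xi/Q(\xi)$ satisfies
\begin{equation}\label{T}
\im T_\xi\ge cx,\qquad|T_\xi-t|\le Cx\qquad\mbox{in }\HH .
\end{equation}

Let $a=J/P$ and $\hat\Theta(t,x)=\Theta(t+ax,x)-\frac12Pt^2$.
Then $\hat\Theta=\hat\Theta_x=0$ on $\{x=0\}$.
With the averages taken at $(t+ax,x)$, there are $c_0,C_0>0$ such that
\[
\hat\Theta_{xx}=\av{\rho((au-1)^2+a^2)}\ge c_0\av\rho,\qquad
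\hat\Theta_{tt}=\av{\rho u^2+\rho}-P\le C_0\av\rho-\tfrac12P .
\]
The last inequality holds because, on $\K$, $\rho u^2\to0$ as $\rho\to0$, and $u$ is bounded away from the vacuum.
With $\lambda^2=c_0/C_0$, we obtain $\hat\Theta_{xx}-\lambda^2\hat\Theta_{tt}\ge\frac12\lambda^2P$.
Duhamel's formula, with $x$ as the time variable, gives $\hat\Theta\ge\frac14\lambda^2Px^2$.
By convexity in $x$, $\hat\Theta_x\ge\hat\Theta/x$. This means that
\[
P\Psi_0-J\Psi'\ge\tfrac14\lambda^2P^2x\qquad\mbox{in }\HH .
\]
Now $\im\big(-\Psi_\xi\overline{Q(\xi)}\big)=\im\big(-(\Psi_\xi+Q(\xi)t)\overline{Q(\xi)}\big)$.
At $\xi=i\epsilon$, this equals $\epsilon(P\Psi_0-J\Psi')+O(\epsilon^2x)$, uniformly in $\HH$.
It is also Lipschitz in $\xi$ for $|\xi|\le\frac14$, with constant $Cx$.
The claim follows by choosing first $\epsilon$ and then $D$ small.

\smallskip
3. \emph{The inner products.}
For $\xi\in D$ and $V\in\K$, define
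\[
\Phi_\xi=\frac1{T_\xi+i},\qquad e_\xi(t,x,V)=\frac{\Phi_\xi(t,x)^2\,\eta_\xi(V)}{Q(\xi)} .
\]
By \eqref{T}, $|\Phi_\xi|\le C(1+|t|+x)^{-1}$ and $|\nabla\Phi_\xi|+|e_\xi|\le C(1+|t|+x)^{-2}$.
Thus $\xi\mapsto e_\xi$ is holomorphic with values in $\mathcal H=L^2(\HH\times\K;\dd\nu_{t,x}\dd x\dd t)$.
The boundary value $\Phi_\xi(t,0)=f(t):=(t+i)^{-1}$ does not depend on $\xi$.

By \eqref{Psi}, $\partial_x\Phi_\xi=\av{e_\xi}$ and $\partial_t\Phi_\xi=-\Phi_\xi^2\av{q_\xi}/Q(\xi)$.
Therefore, \eqref{H2} for the pair $(\xi,\overline{\xi'})$ becomes
\[
(\xi-\overline{\xi'})\av{e_\xi\overline{e_{\xi'}}}
=\partial_x\Phi_\xi\,\partial_t\overline{\Phi_{\xi'}}-\partial_t\Phi_\xi\,\partial_x\overline{\Phi_{\xi'}} .
\]
The right-hand side is a Jacobian.
By Green's formula and the decay above, its integral over $\HH$ is $-\int f\overline{f'}\,\dd t=i\pi/2$. Hence
\begin{equation}\label{szego}
(e_\xi,e_{\xi'})_{\mathcal H}=\frac{i\pi}{2(\xi-\overline{\xi'})}\qquad\mbox{for }\xi,\xi'\in D .
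\end{equation}

\smallskip
4. \emph{Analytic continuation.}
Let $z=\frac{\xi-i\epsilon}{\xi+i\epsilon}$, and expand $E(z):=(\xi+i\epsilon)e_\xi=\sum_nE_nz^n$ near $z=0$.
Identity \eqref{szego} reads $(E(z),E(z'))_{\mathcal H}=\pi\epsilon/(1-z\overline{z'})$.
Thus $\|E_n\|_{\mathcal H}^2=\pi\epsilon$ for all $n$, and
\[
|E_n|\le(n+1)G,\qquad\mbox{where }G:=\Big(\sum_n\frac{|E_n|^2}{(n+1)^2}\Big)^{1/2}\in\mathcal H .
\]
For almost every $p=(t,x,V)$, both $G(p)$ and $\int_0^x\av G(t,y)\,\dd y$ are finite, and
\[
\Phi_\xi(t,x)=f(t)+\int_0^x\av{e_\xi}(t,y)\,\dd y\qquad\mbox{for }\xi\in D .
\]
For such $p$, the power series converge for $|z|<1$.
They extend $e_\xi(p)$ and $\Phi_\xi(t,x)$ holomorphically to $\{\im\xi>0\}$, with
\begin{equation}\label{growth}
|e_\xi(p)|+|\Phi_\xi(t,x)|\le C_p(1-|z|)^{-2}\le C_p'(\im\xi)^{-2}\qquad\mbox{for }|\xi|\le2 .
\end{equation}

Take two such points $p=(t,x,V)$ and $p'=(t',x',V')$, where neither $V$ nor $V'$ is the vacuum.
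Set $g_1=e_\xi(p)\Phi_\xi(t',x')^2$ and $g_2=e_\xi(p')\Phi_\xi(t,x)^2$. Then $g_2\not\equiv0$, and
\[
g_1=g_2\exp\Big(\frac A{1-\xi}+\frac B{1+\xi}\Big),\qquad A=W(V)-W(V'),\quad B=Z(V)-Z(V').
\]
This holds in $D$, and hence for all $\im\xi>0$.

Put $\xi=1-1/k$ with $\im k\ge1$.
Then $|\xi|\le2$, $|1+\xi|\ge1$, and $\im\xi\ge|k|^{-2}$.
By \eqref{growth}, the function $g(k)=k^{-12}g_2$ is holomorphic and satisfies
\[
|g(k)|\le C\min\{1,e^{-A\re k}\}\qquad\mbox{for }\im k\ge1 .
\]
A bounded holomorphic function $g\not\equiv0$ in this half-plane has
\[
\int_\R\frac{\ln|g(s+i)|}{1+s^2}\,\dd s>-\infty ;
\]
see \cite[Chapter II]{Garnett}. Therefore $A=0$.
The substitution $\xi=-1-1/k$ gives $B=0$ in the same way. Hence $V=V'$.

We conclude that $\nu_{t,x}=\alpha\delta_{U_*}+(1-\alpha)\delta_{(0,0)}$ for one non-vacuum state $U_*$ and some function $\alpha(t,x)$.
By \eqref{H1}, $\alpha_t+(u_*+\xi)\alpha_x=0$ for all $\xi\in\Xi$, so $\alpha$ is constant.
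By \eqref{H2}, $\alpha=\alpha^2$.

\smallskip
5. In every case $\nu_{t,x}$ is a constant Dirac mass $\delta_{U_*}$, and \eqref{H1} gives $q_\xi(U_*)=Q(\xi)$.
The function $\xi\mapsto q_\xi(V)$ vanishes identically only if $V$ is the vacuum.
If two non-vacuum states give the same function, then $\exp(\frac A{1-\xi}+\frac B{1+\xi})$ is rational, so that $A=B=0$.
Thus $Q$ determines $U_*$.
\end{proof}

\section{Existence of Strong Traces}

In this section, we prove Theorem \ref{thm:trace}.
The reflection $(x,m,\xi)\to(-x,-m,-\xi)$ preserves Definition \ref{def}, so it is enough to construct $U_+$.

\smallskip
1. Let $\tilde U(t,y)=U(t,h(t)+y)$. For $\xi\in\Xi$,
\[
\partial_t\eta_\xi(\tilde U)+\partial_y(q_\xi-\dot h\eta_\xi)(\tilde U)=-\mu_\xi
\]
for a nonnegative Radon measure $\mu_\xi$ on $\R^2_+$.
Let $Q_\xi\in L^\infty(0,\infty)$ be a weak-$*$ limit point of $\frac1r\int_0^r(q_\xi-\dot h\eta_\xi)(\tilde U)\,\dd y$ as $r\to0$.
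Testing with $\phi\min\{y_+/r,1\}$, where $\phi\in C^1_c(\R^2_+)$, we obtain
\begin{equation}\label{weaktrace}
\iint_{y>0}\big(\eta_\xi\phi_t+(q_\xi-\dot h\eta_\xi)\phi_y\big)\,\dd y\dd t+\int Q_\xi\,\phi(t,0)\,\dd t=\int_{y>0}\phi\,\dd\mu_\xi .
\end{equation}
Almost every $t_0>0$ is a Lebesgue point of $\dot h$ and of all $Q_\xi$, and satisfies
\begin{equation}\label{density}
\mu_\xi\big(B_r(t_0,0)\cap\{y>0\}\big)=o(r)\qquad\mbox{for all }\xi\in\Xi .
\end{equation}
Indeed, a Radon measure that gives no mass to a line has zero one-dimensional density at almost every point of it \cite[Theorem 2.56]{AFP}.

\smallskip
2. Fix such a $t_0$. Set $\sigma=\dot h(t_0)$ and $U^r(t,y)=\tilde U(t_0+rt,ry)$.
Let $\nu$ be the Young measure generated in $\HH$ along any sequence $r\to0$.
Rescaling \eqref{weaktrace} gives \eqref{H1}, with $q_\xi-\sigma\eta_\xi$ in place of $q_\xi$, and with $Q(\xi)=Q_\xi(t_0)$.

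The distribution $\partial_t\eta_\xi(U^r)+\partial_y(q_\xi-\sigma\eta_\xi)(U^r)$ is the sum of two terms.
One is a measure whose local mass in $\HH$ tends to zero, by \eqref{density}.
The other is $\partial_y\big((\dot h(t_0+rt)-\sigma)\eta_\xi(U^r)\big)$.
Hence it tends to zero in $W^{-1,p}_{\rm loc}(\HH)$ for $1<p<2$.
It is also bounded in $W^{-1,\infty}$, so it tends to zero in $H^{-1}_{\rm loc}(\HH)$.
The div-curl lemma \cite{Murat,Tartar} now gives \eqref{H2}, whose right-hand side is unchanged when $q_\xi$ is replaced by $q_\xi-\sigma\eta_\xi$.

The Galilean change $u\to u-\sigma$ turns $(\eta_\xi,q_\xi-\sigma\eta_\xi)$ into a constant multiple of $(\eta_\xi,q_\xi)$, and only enlarges $w_0$.
By Proposition \ref{prop:rigid}, $\nu$ is a constant Dirac mass.
Its position $U_+(t_0)$ depends only on $\sigma$ and the numbers $Q_\xi(t_0)$, and not on the sequence.
Therefore $U^r\to U_+(t_0)$ in $L^1$ on bounded subsets of $\HH$, which is \eqref{trace}.
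The function $U_+$ is measurable, being a limit of averages.

\smallskip
3. Integrate \eqref{trace} in $t$.
Dominated convergence and the continuity of translations in $L^1$ give \eqref{trace2}.
Finally, use the test functions $\chi(t)(1-|x-h(t)|/r)_+$ in Definition \ref{def}(i)--(ii), and let $r\to0$.
By \eqref{trace2}, we obtain \eqref{RH} with $\sigma=\dot h(t)$ for a.e. $t$. \qed

\section{Relative Entropy Estimates for Single Fronts}

In this section, we show how to move one front through a bounded entropy solution at a negligible cost in relative entropy.
We treat the first family. The second follows by the reflection $(x,m)\to(-x,-m)$.

For $V=(\bar\rho,\bar\rho\bar u)$ with $\bar\rho>0$, let
\begin{align*}
\eta(U|V)&=\eta_*(U)-\eta_*(V)-\nabla\eta_*(V)\cdot(U-V),\\
q(U|V)&=q_*(U)-q_*(V)-\nabla\eta_*(V)\cdot(F(U)-F(V)).
\end{align*}
At the vacuum, $\eta(U|V)=\bar\rho$. For $\rho>0$ and $j=\rho(u-\sigma)$,
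\begin{equation}\label{rel}
\begin{split}
&\eta(U|V)=\rho\,e(U|V),\qquad e(U|V):=\tfrac12(u-\bar u)^2+\ln\frac\rho{\bar\rho}-1+\frac{\bar\rho}\rho,\\
&(q-\sigma\eta)(U|V)=j\,e(U|V)+(\rho-\bar\rho)(u-\bar u).
\end{split}
\end{equation}
For a front with states $V_l,V_r$ and weight ratio $a>0$, define
\[
\D(U_-,U_+,\sigma)=a\,(q-\sigma\eta)(U_+|V_r)-(q-\sigma\eta)(U_-|V_l).
\]
If $(U_-,U_+,\sigma)$ is admissible, then \eqref{RH} gives
\begin{equation}\label{Dd}
\D(U_-,U_+,\sigma)=\D(U_-,U_-,\sigma)-a\,d\le\D(U_-,U_-,\sigma).
\end{equation}

\begin{lemma}[Shocks of Arbitrary Strength]\label{lem:shock}
Let $(V_l,V_r)$ be a $1$-shock of strength $s$, and let $0<a<e^{-s}$.
Let $(U_-,U_+,\sigma)$ be admissible, with $\eta(U_-|V_l)\le a\,\eta(U_-|V_r)$.
Then $\rho_->0$ and, with $j=\rho_-(u_--\sigma)$,
\begin{enumerate}
\item[(i)] $\D(U_-,U_+,\sigma)<0$ if $j\le\rho_-${\rm ;}
\item[(ii)] $\D(U_-,U_+,\sigma)\le0$ if $U_+\ne U_-$.
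\end{enumerate}
\end{lemma}

\begin{proof}
1. Since $\rho_l-a\rho_r>0$, the state $U_-$ is not the vacuum. Let $b=a/(1-a)$.
By scaling the density and shifting the velocity, we may assume
\begin{equation}\label{norm}
\rho_l-b(\rho_r-\rho_l)=1,\qquad u_l-b(u_r-u_l)=0 .
\end{equation}
Write $e_0(\rho)=\ln\rho-1+1/\rho$ and $e(U)=\frac12u^2+e_0(\rho)$.
By \eqref{rel} and \eqref{norm}, there are constants $k_0,k_1$ such that, for all $U$ and $\sigma$,
\begin{align}
e(U|V_l)-a\,e(U|V_r)&=(1-a)\big(e(U)-k_0\big),\label{k0}\\
-\D(U,U,\sigma)&=(1-a)\,\Gamma(U,j),\nonumber
\end{align}
where $\Gamma(U,j):=j(e(U)-k_0)+(\rho-1)u+k_1$. By \eqref{Dd},
\begin{equation}\label{DG}
-\D(U_-,U_+,\sigma)=(1-a)\big(\Gamma(U_-,j)+b\,d\big).
\end{equation}

\smallskip
2. For $j\ge1$ and $0<\rho\le j$, put $\tau=2\ln(j/\rho)$ and
\[
H(j,\rho)=j\,e_0(\rho)-\frac{(\rho-1)^2}{2j}+b\,j(\sinh\tau-\tau).
\]
Completing the square in $u$, we have
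\begin{equation}\label{square}
\Gamma(U,j)+b\,j(\sinh\tau-\tau)\ge H(j,\rho)-k_0j+k_1,
\end{equation}
with equality if $u=-(\rho-1)/j$. Differentiation gives
\[
\partial_\rho H=\frac{j^2-\rho^2}{j\rho^3}\Big(\rho(\rho-1)-b(j^2-\rho^2)\Big).
\]
The last factor has exactly one positive root $\hat\rho(j)$.
This root increases with $j$, with $\hat\rho(1)=1$, and $1<\hat\rho(j)<j$ for $j>1$.
It is the unique minimum point of $H(j,\cdot)$ on $(0,j]$.
Let $\hat H(j)=H(j,\hat\rho(j))$, so that $\hat H(1)=0$.

At $\rho=\hat\rho$, we have $b(e^\tau-1)=1-1/\hat\rho$.
Hence $\tau$ increases with $j$, and $(\hat\rho-1)/j=2b\sinh(\tau/2)$.
Each term in
\[
\hat H'(j)=e_0(\hat\rho)+\frac{(\hat\rho-1)^2}{2j^2}+b\big(\sinh\tau-\tau+2\cosh\tau-2\big)
\]
is therefore increasing. Thus $\hat H$ is strictly convex on $[1,\infty)$.

\smallskip
3. Let $j_0=\sqrt{\rho_l\rho_r}>1$.
By \eqref{norm} and \eqref{dformula}, $\hat\rho(j_0)=\rho_l$, the corresponding $\tau$ equals $s$, and $u_l=-(\rho_l-1)/j_0$.
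Since $\D$ vanishes on the shock $(V_l,V_r)$ itself, \eqref{DG}--\eqref{square} give $\hat H(j_0)=k_0j_0-k_1$.
Moreover, $e(V_l|V_r)=\sinh s-s+2\cosh s-2$.
By \eqref{k0} at $U=V_l$, it follows that $\hat H'(j_0)=e(V_l)+b\,e(V_l|V_r)=k_0$.
Strict convexity now yields
\begin{equation}\label{tangent}
\hat H(j)\ge k_0j-k_1\quad\mbox{for }j\ge1,\qquad\mbox{and}\qquad k_1>k_0 .
\end{equation}

\smallskip
4. Write $(\rho,u)$ for the density and velocity of $U_-$, and set $j_1=\max\{1,\rho\}$.
If $\rho>1$, then \eqref{square} and \eqref{tangent} give $\Gamma(U_-,\rho)\ge H(\rho,\rho)-\hat H(\rho)>0$.
If $\rho\le1$, then $e_0(\rho)=\int_\rho^1(1-y)y^{-2}\,\dd y\ge\frac12(\rho-1)^2$, so that $\Gamma(U_-,1)\ge k_1-k_0>0$.

By hypothesis, $e(U_-)\le k_0$, so $\Gamma(U_-,\cdot)$ is nonincreasing.
Hence $\D<0$ whenever $j\le j_1$, which proves (i).
If $j>j_1$ and $U_+\ne U_-$, then $d=j(\sinh\tau-\tau)$ with $\tau=2\ln(j/\rho)$, by \eqref{dformula}.
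Now (ii) follows from \eqref{DG}--\eqref{tangent}.
\end{proof}

We next fix a bounded entropy solution $U$.
The fronts will be moved in a regularized mass coordinate, which keeps the two families apart.
For $\kappa\in(0,1]$, let $\zeta$ be a Lipschitz function with
\[
\partial_x\zeta=\rho+\kappa,\qquad\partial_t\zeta=-m .
\]
The map $(t,x)\mapsto(t,\zeta)$ is bi-Lipschitz.
The \emph{$\zeta$-velocity} of a Lipschitz curve $h$ is $v=\frac{\dd}{\dd t}\zeta(t,h(t))$.
Differentiating $\frac1r\int_0^r\zeta(t,h(t)-y)\,\dd y$ and using \eqref{trace2}, we find
\begin{equation}\label{sigmav}
\dot h=\sigma_v(U_-)\quad\mbox{a.e.},\qquad\mbox{where }\sigma_v(U):=\frac{m+v}{\rho+\kappa}.
\end{equation}
The corresponding mass flux is $j=-v+\kappa\sigma_v$.
We write $\D_h(t)=\D(U_-(t),U_+(t),\dot h(t))$.

\begin{lemma}[Rarefaction Fronts]\label{lem:rar}
Let $\V=\{|\ln\rho|+|u|\le M\}$.
There are $C,\kappa_0>0$, depending only on $\K$ and $M$, with the following property.
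Let $V_l,V_r\in\V$ form a $1$-rarefaction of strength $s\in[-\delta,0)$, and let $a=1$ and $\kappa\le\min\{\delta,\kappa_0\}$.
Then $\D_h\le C\delta|s|$ a.e. along every curve of $\zeta$-velocity $-\rho_l$.
\end{lemma}

\begin{proof}
By \eqref{Dd} and \eqref{sigmav}, it suffices to estimate $\D(U,U,\sigma)$ for $U\in\K$ and $\sigma=\sigma_{-\rho_l}(U)$.
Let $V(y)\in\V$ have density $\bar\rho=\rho_le^{-y}$ and velocity $\bar u=u_l+y$. Then
\[
\D(U,U,\sigma)=\int_0^{|s|}\partial_y(q-\sigma\eta)(U|V(y))\,\dd y .
\]
The derivative $\partial_yq$ is bounded, and $\partial_y\eta=\rho-\bar\rho-\rho(u-\bar u)$.
If $\rho\le\kappa_0$ and $\kappa_0$ is small, then $\partial_y\eta\le-\frac12e^{-M}$ and $\sigma\le-e^{-M}/(4\kappa_0)$.
The integrand is then negative, provided $\kappa_0$ is small enough.

If $\rho\ge\kappa_0$, then $u$ and $\sigma$ are bounded. By \eqref{rel}, the integrand equals
\[
-\frac{(\rho-\bar\rho)^2}\rho+(j-\bar\rho)\,\partial_ye(U|V(y)).
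\]
Here $|j-\bar\rho|=|\rho_l-\bar\rho+\kappa\sigma|\le C\delta$, and the lemma follows.
\end{proof}

For a shock, the shift is usually defined as a Filippov flow \cite{LV}.
We use a covering argument instead, which needs only \eqref{trace}.
Step 3 below uses the familiar fact that a compact set which is null on all curves in a cone of directions has small width; {\it cf.} \cite{ACP}.

\begin{lemma}[Shifts for Shocks]\label{lem:shift}
Let $(V_l,V_r)$ and $a$ be as in Lemma {\rm\ref{lem:shock}}.
There are $L>c>0$ and $\kappa_1>0$ with the following property.
For $\kappa\le\kappa_1$, $0\le t_0<t_1$, $x_0\in\R$, and $\varepsilon>0$, there is a Lipschitz curve $h$ with $h(t_0)=x_0$, with $\zeta$-velocity in $[-2L,-c/2]$, and with
\[
\int_{t_0}^{t_1}(\D_h)_+\,\dd t\le\varepsilon .
\]
\end{lemma}

\begin{proof}
1. Let $\tilde\eta=\eta(\cdot|V_l)-a\eta(\cdot|V_r)$ and $\tilde q=q(\cdot|V_l)-aq(\cdot|V_r)$, so that $\D(U,U,\sigma)=\sigma\tilde\eta-\tilde q$.
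The set $\Pi=\{U\in\K:\tilde\eta\le0\}$ is compact and does not contain the vacuum.
Choose $c>0$ with $\rho\ge2c$ on $\Pi$.
For small $\kappa$, we have $c+\kappa\sigma_{-c}\le\rho$ on $\Pi$. By Lemma \ref{lem:shock}(i),
\begin{equation}\label{slow}
\D(U,U,\sigma_{-c}(U))\le0\qquad\mbox{for }U\in\Pi .
\end{equation}
The same lemma shows that $\tilde q>0$ on $\{\tilde\eta=0\}$.
By compactness, for $L>c$ large and all $\kappa\le1$,
\begin{equation}\label{fast}
\D(U,U,\sigma_{-L}(U))\le0\qquad\mbox{for }U\in\K\setminus\Pi .
\end{equation}

From now on, we work in the coordinates $(t,\zeta)$.
A \emph{path} is a curve with $\zeta$-velocity in $[-2L,-c/2]$, and its \emph{cost} is $\int(\D_h)_+\,\dd t$.
The cost per unit time is bounded by a constant $C_1$.

Call a point $(t,z)$ \emph{good} if there are $r\in(0,1)$ and a neighborhood $O\subset\{|s-t|<r/2\}$ of it such that each $(s,z')\in O$ starts a path on $[s,t+r]$ of cost at most $\varepsilon(t+r-s)$.
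The good points form an open set.

\smallskip
2. \emph{Claim}: Almost every point of every path $h$ is good.

Let $t$ be a time at which the conclusions of Theorem \ref{thm:trace} hold, which is a Lebesgue point of $\D_h$, and at which the $\zeta$-velocity $v_0$ exists.
Let $(t,z)$ be the corresponding point.
The blow-up of $U$ there equals $U_-$ to the left of the line of velocity $v_0$, and $U_+$ to its right.
Consider the forward rays of velocities $-L$ and $-c$. There are three cases.
\begin{itemize}
\item The state just to the left of the first ray is not in $\Pi$. Put $v=-L$.
\item The state just to the right of the second ray is in $\Pi$. Put $v=-c$.
\item Neither holds. Then these two states differ, so that $v_0\in[-L,-c]$, $U_-\in\Pi$, and $U_+\notin\Pi$. Put $v=v_0$.
\end{itemize}
For small $\vartheta>0$, and then for small $r$, there is a path on $[t,t+r]$ of cost at most $C\vartheta r$ which stays within $\vartheta r$ of the ray of velocity $v$. Here $C$ is independent of $\vartheta$ and $r$.

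In the third case, this path is $h$ itself, since $\D_h(t)\le0$ by Lemma \ref{lem:shock}(ii).
In the first two cases, consider the segments of velocity $v$ that fill a strip of width $\vartheta r$ on the indicated side of the ray.
On almost every such segment, almost every point is a Lebesgue point of $U$, and there $\D_h=\D(U,U,\sigma_v(U))$.
This is a continuous function of $U$.
The blow-up takes the indicated value on all but a fraction $O(\vartheta)$ of the strip.
Thus \eqref{slow}--\eqref{fast} and Fubini's theorem provide the required segment.

Since $v$ lies in the interior of $[-2L,-c/2]$, any point within $\vartheta r$ of $(t,z)$ can reach this path in a time $C\vartheta r$, and then follow it.
The total cost is at most $C\vartheta r\le\varepsilon r/2$ for small $\vartheta$. This proves the claim.

\smallskip
3. Let $\Delta$ be the compact triangle swept out on $[t_0,t_1]$ by the paths from the given initial point.
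Let $B\subset\Delta$ be the compact set of points that are not good.
There is $r_0>0$ such that each of these paths spends a time at most $\varepsilon$ within distance $r_0$ of $B$.
Otherwise, by the Arzel\`a--Ascoli theorem, a limiting path would spend a time at least $\varepsilon$ in $B$, contrary to Step 2.

Cover the compact set $\Delta\cap\{{\rm dist}(\cdot,B)\ge r_0/2\}$ by finitely many of the neighborhoods $O$.
From a point of this set, follow the path given by the definition of a good point.
From any other point, follow any path for a fixed time, short enough to stay within $r_0$ of $B$.
The durations are bounded below, so we reach $t_1$ in finitely many steps.
The total cost is at most $\varepsilon(t_1-t_0+2)+C_1\varepsilon$.
Since $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\section{Estimate of the Total Variation}

In this section, we show that every bounded entropy solution with $BV$ data stays in $BV$.

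\begin{proposition}\label{prop:BV}
Let $U$ be a bounded entropy solution with $\|U_0\|_{\rm BV}<\infty$, and let $\V=\{|\ln\rho|+|u|\le10\|U_0\|_{\rm BV}\}$.
Then $U$ takes values in $\V$.
There is $\Lambda>0$, depending only on $\K$ and $\V$, such that, for all $\alpha<\beta$ and $I_t=(\alpha+\Lambda t,\beta-\Lambda t)$,
\begin{equation}\label{localBV}
\TV(U(t);I_t)\le10\Upsilon,\qquad\mbox{where }\Upsilon:=\TV(U_0;I_0).
\end{equation}
On $I_t$, we also have $|\ln\rho-\ln\rho_0(\alpha+)|+|u-u_0(\alpha+)|\le10\Upsilon$.
\end{proposition}

\begin{proof}
Choose $\Lambda\ge\max_\V(|u|+1)$ such that $|q(U|V)|\le\Lambda\eta(U|V)$ on $\K\times\V$.
This is possible because $q(U|V)=O(|U-V|^2)$ and $\eta(U|V)\ge c|U-V|^2$ there.
The cut-off function $\omega(t,x)={\rm dist}(x,\R\setminus I_t)$ satisfies $\omega_t+\Lambda|\omega_x|\le0$.
Fix $\delta>0$. The argument has five steps.

\smallskip
1. \emph{Configurations.}
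A configuration $\cc$ is a finite list of waves \eqref{waves}, with strengths $s_i\ge-\delta$ and positions $\alpha\le x_1\le\dots\le x_n\le\beta$.
We require that they join $V_0=U_0(\alpha+)$ to $V_n=U_0(\beta-)$, through states $V_1,\dots,V_{n-1}$.
Let $\psi_\cc$ be the corresponding step function. Define
\[
g(s)=s_++\varphi(s_+),\qquad K=1+\cosh(\Upsilon/2),
\]
\[
S(\cc)=\sum_ig(s_i),\qquad N(\cc)=n+\frac1\delta\Big(KS(\cc)+\sum_i(s_i)_+\Big).
\]
The quantity $S$ is Nishida's functional. The weight $a_\cc$ is defined by
\[
\ln a_\cc(x)=KS(\cc)-\sum_{\text{$1$-waves},\ x_i<x}g(s_i)-\sum_{\text{$2$-waves},\ x_i>x}g(s_i).
\]
The weight ratio across a $1$-shock is $e^{-g(s)}<e^{-s}$, and symmetrically for a $2$-shock.

If $S(\cc)\le2\Upsilon$, then $s_i\le\Upsilon$ and $1\le a_\cc\le e^{2K\Upsilon}$.
Since $|\sum\varphi(s_i)|=|u_0(\alpha+)-u_0(\beta-)|\le\Upsilon$, we also have
\begin{equation}\label{chain}
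\sum_i|s_i|\le\sum_i|\varphi(s_i)|\le2S(\cc)+\Upsilon\le5\Upsilon .
\end{equation}
In particular, $\TV(\psi_\cc;\R)\le10\Upsilon$ and all $V_i\in\V$.

Approximate $U_0$ on $I_0$ by a step function that samples its values and has the end states above.
Resolve each jump into a $1$-wave and a $2$-wave by solving
\[
s_1-s_2=[\ln\rho],\qquad\varphi(s_1)+\varphi(s_2)=-[u].
\]
If both are shocks, then $\varphi(s_1)+\varphi(s_2)=|[u]|$.
If exactly one is a shock, the other has strength at most $|[\ln\rho]|$ in absolute value.
In all cases, $g(s_1)+g(s_2)\le2(|[\ln\rho]|+|[u]|)$.
After splitting the rarefactions, we obtain a configuration $\cc_0$ with
\[
S(\cc_0)\le2\Upsilon,\qquad\int\omega(0,x)\,a_{\cc_0}\,\eta(U_0|\psi_{\cc_0})\,\dd x\le\delta,
\]
provided the sampling is fine enough.
Let $\mathcal C$ be the set of configurations with $S\le2\Upsilon$ and $N\le N(\cc_0)$.
It is a finite union of compact finite-dimensional sets, on each of which $N$ is continuous.

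\smallskip
2. \emph{The functional.}
By the energy inequality, $\eta_*(U(t))$ agrees for a.e. $t$ with a weak-$*$ right-continuous function $E_t\in L^\infty(\R)$.
This function has left limits $E_{t-}\ge E_t$, and $E_0\le\eta_*(U_0)$.
By convexity, $E_t\ge\eta_*(U(t))$ for every $t$. Define
\[
\mathcal F(t,\cc)=\int\omega\,a_\cc\,\big(\eta(U(t)|\psi_\cc)+E_t-\eta_*(U(t))\big)\,\dd x,\qquad
\mathcal E(t)=\min_{\cc\in\mathcal C}\mathcal F(t,\cc).
\]
The integrand is affine in $(U(t),E_t)$, with coefficients that are continuous in $L^1$ with respect to $(t,\cc)$.
Therefore the minimum is attained, and
\begin{equation}\label{lsc}
\mathcal E(0)\le\delta,\qquad\mathcal E(t)\le\liminf_{s\uparrow t}\mathcal E(s).
\end{equation}

\smallskip
3. \emph{Structure of a minimizer.}
Fix $t_0\ge0$. Among the minimizers of $\mathcal F(t_0,\cdot)$, choose $\cc$ with the least $N$.
It has no waves of strength zero.
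Waves at the same position can be permuted without changing $\psi_\cc$, $a_\cc$, $S$, or $N$.
We claim that no shock shares its position with another wave of its own family.

Suppose that two such waves have strengths $s'>0$ and $s''\ne0$.
Replace them by a wave $s$ of the same family and a wave $r$ of the other family, with the same total increment.
Let $\chi(s)=\varphi(s)-s$, so that $g(s)=2s_++\chi(s)$. By \eqref{waves},
\begin{equation}\label{interact}
s=s'+s''+r,\qquad2r+\chi(s)+\chi(r)=\chi(s')+\chi(s'').
\end{equation}
The function $\chi$ vanishes on $(-\infty,0]$, and is increasing and strictly convex on $[0,\infty)$.
Thus the left-hand side of the second equation increases strictly with $r$.

\emph{Case 1}: $s''>0$.
Then $\chi(s'+s'')>\chi(s')+\chi(s'')$, so $r<0$.
By \eqref{interact}, $2s+\chi(s)=g(s')+g(s'')$. Hence $s>0$, and $S$ and $a_\cc$ are unchanged.
Split the rarefaction into $\lceil|r|/\delta\rceil$ waves.
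Then $n$ increases by less than $|r|/\delta$, while $\sum(s_i)_+$ decreases by $|r|$.
Thus $N$ decreases.

\emph{Case 2}: $s''<0$.
Then $\chi(s'+s'')<\chi(s')$, so $r>0$ and $s>s''\ge-\delta$.
By \eqref{interact}, $g(r)=\chi(s')-\chi(s)$. Hence $\ell:=s'-s_+>0$, and $S$ decreases by exactly $2\ell$.
Since $g'\le K$ on $(0,\Upsilon]$,
\[
r\le g(r)\le g(s')-g(s)\le K\ell .
\]
It follows that $\ln a_\cc$ decreases everywhere by at least $K\ell$, and that $N$ decreases.

In both cases, the new configuration is in $\mathcal C$, has the same $\psi_\cc$, has no larger weight, and has smaller $N$.
This contradicts the choice of $\cc$.
Thus, at each position, each family is absent, or consists of one shock, or consists of rarefactions only.
We list the $1$-waves first.

\smallskip
4. \emph{Evolution.}
Choose $\kappa$ so small that Lemmas \ref{lem:rar}--\ref{lem:shift} apply to all waves of $\cc$, and let $\varepsilon>0$.
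Starting at $t_0$, move each shock along the curve of Lemma \ref{lem:shift} or of its reflection.
Move each $1$-rarefaction with $\zeta$-velocity $-\rho_l$, and each $2$-rarefaction with $\zeta$-velocity $\rho_r$.

All $1$-waves have negative $\zeta$-velocity, and all $2$-waves have positive $\zeta$-velocity.
Within a group of rarefactions, the $\zeta$-velocities increase strictly from left to right.
Hence the curves satisfy $h_1<\dots<h_n$ on an interval $(t_0,t_1]$ that does not depend on $\varepsilon$.

Let $a_i$ be the weight between $h_i$ and $h_{i+1}$, where $h_0=-\infty$ and $h_{n+1}=\infty$.
Test the inequality $\partial_t\eta(U|V_i)+\partial_xq(U|V_i)\le0$ between the times $t_0$ and $t\le t_1$ with
\[
a_i\,\omega\,\min\big\{1,\ r^{-1}{\rm dist}\big(x,\R\setminus(h_i,h_{i+1})\big)\big\}.
\]
Let $r\to0$ by means of \eqref{trace2}, and sum over $i$.
The terms with derivatives of $\omega$ are nonpositive. For the moved configuration $\cc(t)$, we obtain
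\begin{equation}\label{evol}
\begin{split}
&\mathcal F(t,\cc(t))-\mathcal F(t_0,\cc)\\
&\quad\le\sum_i\int_{t_0}^t\omega(s,h_i)\Big(a_i(q-\dot h_i\eta)(U^i_+|V_i)-a_{i-1}(q-\dot h_i\eta)(U^i_-|V_{i-1})\Big)\,\dd s,
\end{split}
\end{equation}
where $U^i_\pm$ are the traces on $h_i$.
By Lemmas \ref{lem:rar}--\ref{lem:shift} and \eqref{chain}, the right-hand side is at most $C\delta(t-t_0)+Cn\varepsilon$.
Here $C$ depends only on $\K$, $\V$, $\Upsilon$, and $\beta-\alpha$.
Projecting the positions onto $[\alpha,\beta]$ does not change $\mathcal F$, and gives an element of $\mathcal C$.
Letting $\varepsilon\to0$, we conclude that
\begin{equation}\label{dini}
\mathcal E(t)\le\mathcal E(t_0)+C\delta(t-t_0)\qquad\mbox{for }t\in[t_0,t_1].
\end{equation}

\smallskip
5. By \eqref{lsc} and \eqref{dini}, the inequality $\mathcal E(t)\le\delta+C\delta t$ can be continued to all $t\ge0$.
Fix $t$, and let $\delta\to0$.
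The step functions of the minimizers then converge to $U(t)$ in measure on $I_t$.
All the assertions follow from \eqref{chain} and the lower semicontinuity of the variation.
\end{proof}

\begin{lemma}\label{lem:single}
If $U_0$ is a constant or a single admissible shock, then the constant or the traveling shock is the only bounded entropy solution.
\end{lemma}

\begin{proof}
For constant data, use Proposition \ref{prop:BV} with $\Upsilon=0$.
For a shock at $x=0$, apply \eqref{evol} to this one front on $[0,t]$.
We have $|h(t)|\le Ct$, independently of $\varepsilon$, $\alpha$, and $\beta$.
Let $\varepsilon\to0$, and then $(\alpha,\beta)\to\R$.
It follows that $U(t)$ is a translate of $U_0$.
The conservation of mass determines the position of the jump.
\end{proof}

\section{Proof of the Main Theorem}

Existence is known \cite{Nishida}, and the bounds are given by Proposition \ref{prop:BV}.
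It remains to prove uniqueness.
With \eqref{localBV} in hand, we can use the local comparison argument of \cite{BL,Bressan}.
Let $U$ be any bounded entropy solution with data $U_0$.

\smallskip
1. By Proposition \ref{prop:BV}, $\|U(t)\|_{\rm BV}$ is bounded.
By \eqref{E}, $U$ is then Lipschitz in time with values in $L^1_{\rm loc}$, and $U\in BV_{\rm loc}(\R^2_+)$.
In particular, for every $\tau\ge0$, $U(\tau+\cdot)$ is a bounded entropy solution with data $U(\tau)$.

Conditions \eqref{RH} hold at $\mathcal H^1$-almost every jump point of $U$.
By the slicing theorem for $BV$ functions \cite[Theorem 3.108]{AFP}, for a.e. $\tau$, every jump of $U(\tau)$ is an admissible shock.

\smallskip
2. Fix such a $\tau$.
Let $U'$ be a bounded entropy solution with $\|U'(0)\|_{\rm BV}<\infty$, and with $U'(0)=U(\tau)$ on an open interval $I$.
We claim that, for every interval $J'\Subset I$,
\begin{equation}\label{tangency}
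\|U(\tau+r)-U'(r)\|_{L^1(J')}=o(r)\qquad\mbox{as }r\downarrow0 .
\end{equation}

Take $\Lambda$ as in Proposition \ref{prop:BV} for both solutions.
Given $\varepsilon>0$, choose $x_0<\dots<x_n$ in $I$ with $J'\subset(x_0,x_n)$ and $\Upsilon_i:=\TV(U(\tau);(x_{i-1},x_i))\le\varepsilon$.

The rescaled solutions $U(\tau+rt,x_i+rx)$ and $U'(rt,x_i+rx)$ have uniformly bounded variation and are uniformly Lipschitz in time.
Their limit points as $r\to0$ are bounded entropy solutions with the same data, which are a constant or a single admissible shock.
By Lemma \ref{lem:single}, these limits coincide.
Thus the intervals $\{|x-x_i|\le\Lambda r\}$ contribute $o(r)$ to \eqref{tangency}.

Next, let $I^i_t=(x_{i-1}+\Lambda t,x_i-\Lambda t)$, $A_i=\nabla F(U(\tau,x_{i-1}+))$, and $N_i(U)=F(U)-A_iU$.
The difference $w(t)=U(\tau+t)-U'(t)$ vanishes on $I^i_0$ at $t=0$, and solves
\[
\partial_tw+A_i\partial_xw=\partial_x\big(N_i(U'(t))-N_i(U(\tau+t))\big).
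\]
By Proposition \ref{prop:BV}, both solutions have variation $O(\Upsilon_i)$ on $I^i_t$, and $\nabla N_i=O(\Upsilon_i)$ on the convex hull of their values.
The right-hand side is therefore a measure of mass at most $C\Upsilon_i^2$ on $I^i_t$.
The matrix $A_i$ has distinct eigenvalues in $[-\Lambda,\Lambda]$.
Integration along its characteristics gives $\|w(r)\|_{L^1(I^i_r)}\le Cr\Upsilon_i^2$.
The sum over $i$ is at most $C\varepsilon r$, which proves \eqref{tangency}.

\smallskip
3. Fix $t>0$ and a bounded interval $J$.
Take the semigroup of Theorem \ref{thm:CR} with $M>3\sup_\tau\|U(\tau)\|_{\rm BV}$.
Let $J'=J+[-\Lambda_St,\Lambda_St]$, and let $I\Supset J'$ be a bounded open interval.
Define $\hat U(\tau)\in\mathcal D$ to be $U(\tau)$ on $I$, and $(1,0)$ elsewhere.
By \eqref{Lip}, the function $Y(\tau)=S_{t-\tau}\hat U(\tau)$ satisfies
\[
\|Y(\tau+r)-Y(\tau)\|_{L^1(J)}\le L_S\|U(\tau+r)-S_r\hat U(\tau)\|_{L^1(J')} .
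\]
The right-hand side is $O(r)$ uniformly in $\tau$.
By \eqref{tangency}, it is $o(r)$ for a.e. $\tau$.
Hence $Y$ is constant in $L^1(J)$, that is, $U(t)=S_t\hat U(0)$ on $J$.

For two solutions with data $U_0$, we may use the same $M$ and $I$.
They then agree on $J$ at time $t$.
Since $t$ and $J$ are arbitrary, Theorem \ref{thm:main} is proved. \qed

\section{Convergence of the Isothermal Limit and Other Approximations}

In this section, we assume $\|U_0\|_{\rm BV}<\infty$ and consider three families of approximate solutions.

\smallskip
(A) \emph{Isentropic flows.}
Let $U^\gamma$ be the entropy solutions of \cite[Theorem 2.1]{CHW} for the pressure $\rho^\gamma/\gamma$.
We assume that their data converge a.e. to $U_0$ as $\gamma\to1$, and satisfy $|u|+(\rho^\theta-1)/\theta\le C$ uniformly, where $\theta=\frac{\gamma-1}2$.

\smallskip
(B) \emph{Viscous approximations.}
Let $U^\varepsilon$ be smooth solutions of $\partial_tU+\partial_xF(U)=\varepsilon\partial_x^2U$, with positive density and with values in a fixed invariant region $\K$; {\it cf.} \cite{HW}.
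We assume that their data converge a.e. to $U_0$ as $\varepsilon\to0$.

\smallskip
(C) \emph{Difference schemes.}
Take cells of length $\ell\to0$ and the time step $k=\ell/(C_0|\ln\ell|)$, where $C_0$ is large, depending on $U_0$.
Start from $U_0$.
At each time $t_n=nk$, replace the solution by its cell averages, and replace any average of density less than $\ell^2$ by $(\ell^2,0)$.
Between these times, solve the Riemann problems exactly.
Fixed cells give the Godunov scheme, and staggered cells give the Lax--Friedrichs scheme.
Denote the result by $U^\ell$.

\begin{theorem}\label{thm:conv}
Each of the families {\rm (A)--(C)} converges to the solution of Theorem {\rm\ref{thm:main}} in $L^p_{\rm loc}(\R^2_+)$ for all $p<\infty$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:main}, it is enough to show that every sequence has a subsequence converging to a bounded entropy solution with data $U_0$.
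For (A), this is \cite[Theorem 2.3]{CHW}.

\smallskip
1. For (B), the energy identity bounds $\varepsilon\rho\big((\ln\rho)_x^2+u_x^2\big)$ in $L^1_{\rm loc}$.
For $|\xi|<\frac12$, we have $|\partial_x\eta_\xi|\le C\rho^{2/3}(|(\ln\rho)_x|+|u_x|)$, so that $\varepsilon\partial_x\eta_\xi\to0$ in $L^2_{\rm loc}$.
By convexity, $\partial_t\eta_\xi+\partial_xq_\xi-\varepsilon\partial_x^2\eta_\xi$ is nonpositive, and it is therefore a locally bounded family of measures.
Since $\partial_t\eta_\xi+\partial_xq_\xi$ is bounded in $W^{-1,\infty}$, Murat's lemma \cite{Tartar} shows that it is compact in $H^{-1}_{\rm loc}$.
Theorem \ref{thm:HW} applies, and the limit satisfies Definition \ref{def}.

\smallskip
2. For (C), we follow the standard argument of Ding--Chen--Luo \cite{DCL}.
Choose $\K$ containing the values of $U_0$.
Since $\varphi(s)\ge s$, the middle state of a Riemann problem satisfies $W_m\le W_l$ and $Z_m\le Z_r$.
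As $\K$ is convex, $U^\ell$ takes values in $\K$ for small $\ell$.
After the cut-off, $|\ln\rho|+|u|\le C|\ln\ell|$ in each cell.
The wave speeds obey a bound of the same form, so the Courant condition holds for large $C_0$.

Let $\eta$ be one of $\pm\rho$, $\pm m$, $\eta_*$, or $\eta_\xi$ with $|\xi|<\frac12$, and let $q$ be its flux.
On $\K$, $\eta$ is convex, $|\eta|\le C\rho^{2/3}$, $|\nabla\eta|\le C\rho^{-1/2}$, and $|U|\le C\rho^{3/4}$.
Integration along segments shows that $\eta$ is H\"older continuous with exponent $\frac13$.

Let $U^n=U^\ell(t_n-)$, with $U^0=U_0$, and denote cell averages by a bar. Then
\[
\partial_t\eta(U^\ell)+\partial_xq(U^\ell)=-\mu^\ell+\mathcal R^\ell+\mathcal R_1^\ell,\qquad
\mathcal R^\ell=\sum_n\big(\overline{\eta(U^n)}-\eta(U^n)\big)\,\delta_{t=t_n}.
\]
The measure $\mu^\ell\ge0$ consists of the shock dissipation and the terms $\big(\overline{\eta(U^n)}-\eta(\overline{U^n})\big)\delta_{t=t_n}$.
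The measure $\mathcal R_1^\ell$ comes from the cut-off, and has local mass $O(\ell^{4/3}/k)\to0$.
Each term of $\mathcal R^\ell$ has zero cell averages. Hence, for $0<\beta\le1$,
\[
|\mathcal R^\ell(\phi)|\le C\ell^\beta\|\phi\|_{C^{0,\beta}}\sum_n\int|U^n-\overline{U^n}|^{1/3}\,\dd x,
\]
where only the cells meeting the support of $\phi$ are counted.

First take $\beta=1$ and $\eta=\eta_*$, which is uniformly convex on $\K$.
This gives, locally, $\sum_n\int|U^n-\overline{U^n}|^2\,\dd x\le C\ell/k\le C|\ln\ell|$.
Next take $\beta=\frac9{10}$. By H\"older's inequality,
\[
|\mathcal R^\ell(\phi)|\le C\ell^{9/10}k^{-5/6}|\ln\ell|^{1/6}\|\phi\|_{C^{0,9/10}} .
\]
Thus $\mathcal R^\ell\to0$ in $W^{-1,20/19}_{\rm loc}$, and $\mu^\ell$ is locally bounded.
As in Step 1, the entropy production is compact in $H^{-1}_{\rm loc}$, and Theorem \ref{thm:HW} applies.
The same estimates hold for test functions that do not vanish at $t=0$.
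Hence the limit satisfies Definition \ref{def} with data $U_0$.
\end{proof}

\begin{remark}
For data of small variation, the limit in {\rm (B)} was identified by Bianchini--Bressan \cite{BB} through uniform $BV$ bounds.
For the Godunov scheme, such bounds can fail for some systems, as shown by Baiti--Bressan--Jenssen \cite{BBJ}.
Theorem {\rm\ref{thm:conv}} uses no bound on the variation of the approximate solutions.
\end{remark}

\end{document}
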